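# Dwork's conjecture under optimal decay conditions

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We determine exactly how fast the coefficients of a Frobenius matrix must decay for its unit root zeta functions to continue meromorphically to a given $p$-adic disc. Apart from this decay, nothing is assumed about the rank, the Newton polygons, the base variety or the lifting of Frobenius.

The unit root part of an overconvergent F-crystal, such as the one attached to Kloosterman sums, is usually not overconvergent. Its coefficients decay only logarithmically [4], and the trace formula continues its $L$-function only to a small disc. Dwork [3] conjectured that this $L$-function is nevertheless meromorphic everywhere. Wan proved the conjecture in two forms, neither of which contains the other.

- In [13] the ambient $\sigma$-module need only be $c\log$-convergent, and the conclusion is meromorphy in $|T|<p^c$. The module must be ordinary up to the slope considered, that slope must have multiplicity one, and the base is a torus with the $q$-th power lifting. Haessig [7] later simplified the proof for slope zero.
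- In [14] and [15] the finite rank, the Newton polygons and the smooth affine base are arbitrary, but the module and the lifting must be overconvergent. Under overconvergence and ordinariness, Grosse-Klönne [6] obtained meromorphy over the whole weight space.

The last section of [13] also indicates how to treat ordinary modules of higher rank on the torus. Our theorem contains both forms, and it sharpens the first even under all of its hypotheses.

Let $R$ be a complete discrete valuation ring, of either characteristic, with residue field $\mathbf F_q$ of characteristic $p$, uniformizer $\pi$ and fraction field $K$. Put $\operatorname{ord}\pi=1$ and $|\pi|=1/p$, and fix compatible roots $\pi^{1/e}$. Let $O$ be the completed maximal unramified extension of $R$. A series $F=\sum F_uz^u$ in $z=(z_1,\dots,z_n)$, whose coefficients are elements of $R$ or matrices over $R$, is *convergent* if $\operatorname{ord}F_u\to\infty$. We consider the following data:

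- a locally closed subvariety $X\subset\mathbf A^n$ over $\mathbf F_q$, possibly singular;
- a lifting of Frobenius $\sigma(z_i)=z_i^q+\pi f_i(z)$, with $f_i$ convergent;
- a convergent square matrix $B(z)$, the matrix of a $\sigma$-module $\phi$. It may be countably infinite if it is *nuclear*, meaning that its columns tend to zero.

Laurent series on a torus are included by embedding $\mathbf G_m^n$ in $\mathbf A^{2n}$. The modules of [14] are included by lifting $\sigma$ and $B$ to an ambient affine space.

The points $x\in\mathbf A^n(\bar{\mathbf F}_q)$ have unique liftings $\xi(x)\in O^n$ with $\xi(x^q)=\sigma(\xi(x))$. For $x$ of degree $d$, write
$$\det\bigl(I-T\,B(\xi(x))B(\xi(x^q))\cdots B(\xi(x^{q^{d-1}}))\bigr)=\prod_\alpha(1-\alpha T).$$
For $s\in\mathbf Q$ and $k\in\mathbf Z$, the $k$-th unit root zeta function of slope $s$ is
$$L_s(\phi^k,T)=\prod_{x}\ \prod_{\operatorname{ord}\alpha=sd}\bigl(1-(\pi^{-sd}\alpha)^kT^d\bigr)^{-1},$$
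where $x$ runs over the closed points of $X$.

Fix a real number $c>0$ and put $\varepsilon(u)=\operatorname{ord}F_u-c\log_q(1+|u|)$. We consider three increasingly strong conditions on $F$ as $|u|\to\infty$:

(a) $\liminf \varepsilon(u)/\log|u|\ge0$;

(b) $\varepsilon(u)$ is bounded below;

(c) $\varepsilon(u)\to\infty$.

Condition (a) is Wan's $c\log$-convergence. For an infinite matrix in case (b), we also require that $\inf_u\varepsilon(u)$, computed on the $j$-th column, tend to infinity with $j$. In case (c) this follows from nuclearity.

A series $\sum a_mT^m$ is *bounded on the open disc* $|T|<p^c$ if $\operatorname{ord}a_m-cm$ is bounded below. It *converges on the closed disc* $|T|\le p^c$ if $\operatorname{ord}a_m-cm\to\infty$. Quotients of such series are called, respectively, *of bounded type* on the open disc and *meromorphic on the closed disc*. Meromorphy on the open disc means meromorphy on every smaller closed disc.

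**Theorem 1.1.** *Let $s\in\mathbf Q$ and $k\in\mathbf Z$.*

(a) *If $B$ and the $f_i$ satisfy* (a), *then $L_s(\phi^k,T)$ is meromorphic on $|T|<p^c$.*

(b) *If they satisfy* (b), *then it is of bounded type on $|T|<p^c$. For rational $c$ it therefore has only finitely many zeros and poles in this open disc.*

(c) *If they satisfy* (c), *then it is meromorphic on $|T|\le p^c$.*

In particular, Dwork's conjecture holds in the whole plane for all $\infty\log$-convergent data.

Each of the three conditions is the exact threshold for its conclusion. Given any function $\omega:\mathbf Z_{\ge1}\to\mathbf R_{\ge0}$, say that $F$ has *profile* $\omega$ if $\operatorname{ord}F_u\ge\omega(\ell)$ whenever $q^{\ell-1}\le|u|<q^\ell$.

**Theorem 1.2.** *Consider all data of finite rank in which $B$ and the $f_i$ have profile $\omega$. The associated functions $L_s(\phi^k,T)$ are*

(a) *all meromorphic on $|T|<p^c$ if and only if $\liminf\omega(\ell)/\ell\ge c$;*

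(b) *all of bounded type on $|T|<p^c$ if and only if $\omega(\ell)-c\ell$ is bounded below;*

(c) *all meromorphic on $|T|\le p^c$ if and only if $\omega(\ell)-c\ell\to\infty$.*

The necessity in (a) is essentially Wan's counterexample [12] to Katz's conjecture; see also [2]. Our examples for (b) and (c) are lacunary series of the same kind. The conditions are optimal as conditions on decay. They are not necessary for an individual module.

We also prove a family version of Theorem 1.1, in which the disc does not shrink as the weight moves through weight space (Theorem 6.2).

The difficulty in Dwork's conjecture is that the pure slope parts do not inherit the decay of $B$. We therefore enlarge the coefficient ring by adjoining the solutions of contracting equations $y^\sigma=G(y)$ and $y=G(y^\sigma)$. Equations of the first kind account for arbitrary liftings and for subvarieties. Those of the second kind account for the Hodge-Newton decomposition. The pure slope parts of a module over the enlarged ring are again defined over it (Theorem 5.1), and every module over it has an $L$-function of the required type (Theorem 4.1).

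The adjoined variables are removed by letting the contraction act on differential forms. This is a $p$-adic version of the Atiyah-Bott formula [1], as used by Ruelle [10] and, on Grassmann bundles, by Fried [5]. In rank one it is close to Wan's limiting $\sigma$-module [13]. Grosse-Klönne [6] had already expressed the slope parts of ordinary overconvergent modules as virtual nuclear overconvergent modules. We use Serre's theory of Fredholm determinants [11], but no earlier case of Dwork's conjecture.

Section 2 contains the estimates on power series, and Section 3 constructs the enlarged ring. Section 4 treats its $L$-functions and Section 5 its slope decompositions. Theorem 1.1 and its family version are proved in Section 6, and Theorem 1.2 in Section 7.

## 2. Small families of power series

Condition (a) for $c$ implies condition (c) for every $c'<c$. So we fix $c$ and one of the cases (b), (c), and we treat these two cases together.

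To handle parameters, let $\mathbf C\supset O$ be a completed algebraic closure of $K$. Let $\Lambda$ be a closed $R$-subalgebra of the ring of functions from some set to the integers of $\mathbf C$. For $\lambda\in\Lambda$, $\operatorname{ord}\lambda$ is the infimum of the orders of its values. Coefficients lie in $R$ unless $\Lambda$ is mentioned, and Theorem 1.1 needs only $\Lambda=R$.

Let $z$ now be a countable set of variables. Let $F=(F_i)_{i\in I}$ be a countable family of formal series $F_i=\sum_uF_{i,u}z^u$ over $\Lambda$. The *excess* of the term $F_{i,u}z^u$ is
$$\varepsilon(i,u)=\operatorname{ord}F_{i,u}-c\log_q(1+|u|),$$
and $v(F)$ is the infimum of the excesses.

*Definition* 2.1. In case (b), $F$ is *small* if $\operatorname{ord}F_{i,u}\to\infty$ and $v(F)>-\infty$. In case (c), $F$ is *small* if $\varepsilon(i,u)\to\infty$. The limits are taken as $(i,u)$ leaves every finite set. A matrix is small if the family of its entries is small. We write $\mathcal A(z)$ for the set of single small series over $R$.

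Finite unions and sums of small families are small. If $F$ is small with coefficients in $\pi R$, then $F/\pi$ is small.

**Lemma 2.2.** *Let $F,F'$ be small families over $\Lambda$.*

(i) *The family $(F_iF'_j)_{i,j}$ is small.*

(ii) *Let $G=(G_j)$ be a family in $\mathcal A(z')$, with one member for each variable $z_j$, and with $v(G)>-\infty$. Then $F(G)$ is small.*

(iii) *If $G$ is small with coefficients in $\pi R$, then the family $(G^\beta)_\beta$ of all monomials in $G$ is small.*

*Proof.* It suffices to check the conditions on the terms obtained by expanding, before equal monomials are collected. Consider a product of $m$ terms, with orders $o_b\ge0$ and excesses $\varepsilon_b\le o_b$. If the $a$-th factor has the largest degree, the product has excess at least
$$\varepsilon_a+\sum_{b\ne a}o_b-c\log_qm.\tag{2.1}$$
Taking $m=2$ proves (i).

In (ii), the terms coming from $F_{i,u}G^u$ have order at least $\operatorname{ord}F_{i,u}$. By (2.1) they have excess at least $\varepsilon(i,u)+\min(0,v(G))$. Each single $G^u$ is small by (i), so (ii) follows.

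In (iii), a product of $m$ terms has order at least $m$ and excess at least $v(G)+m-1-c\log_qm$. Both bounds tend to infinity with $m$, and for each fixed $m$ we apply (i). $\square$

The lemma remains true if some variables anticommute, since this only changes signs and deletes terms.

**Lemma 2.3.** *If the matrix $B$ of Section 1 satisfies* (b) *or* (c), *then a conjugate of $B$ by a constant diagonal matrix is small.*

*Proof.* Only infinite matrices need an argument. The value $v_j$ of $v$ on the $j$-th column tends to infinity. Choose integers $a_j\to\infty$ with $0\le a_j\le\max(0,v_j/2)$. The series $\pi^{a_i-a_j}B_{ij}$ lies in $\mathcal A(z)$. Its excesses are at least $a_i+v_j-a_j$, which tends to infinity with $(i,j)$. $\square$

Such a conjugation changes no principal minor of the products defining the Euler factors, so it does not change those factors.

## 3. Admissible functions

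In Sections 3–5, $X$ is a reduced affine scheme of finite type over $\mathbf F_q$, and $\mathcal P(X)$ is the perfect closure of its coordinate ring. For a function $f:X(\bar{\mathbf F}_q)\to O$, put $f^\sigma(x)=f(x^q)$. This operation is invertible. For $f\in\mathcal P(X)$, let $[f]$ be its pointwise Teichmüller lift.

*Definition* 3.1. A *tower* on $X$ is a countable family $z$ of $O$-valued functions, obtained from the empty family by finitely many steps of the following kinds.

- *Teichmüller step.* Adjoin $[f]$ for some $f\in\mathcal P(X)$.
- *Forward step.* Adjoin the solution $y=(y_j)_{j\in J}$ of $y^\sigma=G(z,y)$.
- *Backward step.* Adjoin the solution $y=(y_j)_{j\in J}$ of $y=G(z,y^\sigma)$.

Here $z$ denotes the functions already constructed, and $G=(G_j)_{j\in J}$ is a small family with coefficients in $\pi R$.

The solutions exist and are unique, because the composite of the maps $G(z(x),\cdot)$ around a Frobenius orbit is a contraction of $O^J$. By uniqueness, the Frobenius automorphism of $O$ carries $y(x)$ to $y(x^q)$.

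A family of functions is *admissible* if it equals $F(z)$ for a tower $z$ and a small family $F$. If $F$ has coefficients in $\Lambda$, we say *admissible over $\Lambda$*. Let $\mathcal R(X)$ be the set of single admissible functions.

A union of two towers is a tower. So is the image of a tower under $\sigma^{\pm1}$, and so is its restriction to an affine subvariety. By Lemma 2.2, admissibility is therefore preserved by finite unions, sums, products, $\sigma^{\pm1}$, restriction, and substitution into small families. In particular $\mathcal R(X)$ is a ring.

**Lemma 3.2.** *Let $z$ be a tower and $w$ a finite family of $O$-valued functions with $w^\sigma=H(z,w)$. Suppose that $H$ is small and that its reduction modulo $\pi$ does not involve $w$. Then $w^\sigma=H(z,0)+y$, where $y$ is obtained from $(z,z^\sigma)$ by a forward step. In particular $w$ is admissible.*

*Proof.* Write $H=H(z,0)+\pi H_1(z,w)$. The family $y=w^\sigma-H(z,0)=\pi H_1(z,w)$ satisfies
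$$y^\sigma=\pi H_1\bigl(z^\sigma,H(z,0)+y\bigr).\qquad\square$$

**Lemma 3.3.** *Let $z$ be the Teichmüller lifts of the coordinates of $\mathbf A^n$.*

(i) *If the $f_i$ are small, the lifting $\xi$ of Section 1 is admissible.*

(ii) *For a polynomial $g$ over $\mathbf F_q$, the function $[g]^q$ is a polynomial in $z$ and in one function obtained from $z$ by a forward step.*

*Proof.* We have $z^\sigma=z^q$, and $(a+\pi w)^q\equiv a^q \pmod{\pi^2}$ as polynomials. For (i), write $\xi=z+\pi w$. Then
$$w^\sigma=\pi^{-1}\bigl((z+\pi w)^q-z^q\bigr)+f(z+\pi w).$$
For (ii), lift $g$ to $\tilde g\in R[z]$ and write $[g]=\tilde g(z)+\pi w$. Then $[g]^q=\tilde g(z^q)+\pi w^\sigma$ and
$$w^\sigma=\pi^{-1}\bigl((\tilde g(z)+\pi w)^q-\tilde g(z^q)\bigr).$$
Lemma 3.2 applies to both equations. $\square$

**Proposition 3.4.** *If an admissible family $f$ takes values in $\pi O$, then $f/\pi$ is admissible. Moreover $\mathcal R(X)/\pi\mathcal R(X)=\mathcal P(X)$, and an element of $\mathcal R(X)$ is a unit if its reduction is a unit.*

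*Proof.* Write $f=F(t,y)$, where $t$ is the Teichmüller part of a tower and $y$ is the rest. Dividing the defining equations by $\pi$ shows that $y'=y/\pi$ is admissible. Since $F$ has only finitely many unit coefficients,
$$F_i(t,\pi y')=P_i(t)+\pi F_i'(t,y'),$$
where $F'$ is small and the $P_i$ are polynomials, almost all zero.

It remains to divide by $\pi$ a polynomial $P(t)$ that takes values in $\pi O$. There is a polynomial $\delta$ with $P(t^q)=P(t)^q+\pi\delta(t)$. So $w=P(t)/\pi$ satisfies $w^\sigma=\delta(t)+\pi^{q-1}w^q$, and Lemma 3.2 applies.

The reduction of an admissible function is a polynomial in the reductions of the $t$'s. Reduction thus maps $\mathcal R(X)$ onto $\mathcal P(X)$, and we have just shown that its kernel is $\pi\mathcal R(X)$. If $\bar f$ is a unit, then $f[\bar f^{-1}]=1+\pi g$ with $g\in\mathcal R(X)$, and $\sum_j(-\pi g)^j$ is admissible. $\square$

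## 4. $L$-functions of admissible matrices

Let $N$ be a square matrix, admissible over $\Lambda$. For $x$ of degree $d$, put
$$N_x=N(x)N(x^q)\cdots N(x^{q^{d-1}}),\qquad L(N,T)=\prod_x\det(I-T^dN_x)^{-1}.$$
The entries of $N_x$ tend to zero, so the determinant is defined at each value of the parameter. Identities involving $\Lambda$ are understood, and checked, at each such value.

Call $\sum a_mT^m\in1+T\Lambda[[T]]$ *good* if $\operatorname{ord}a_m-cm$ is bounded below in case (b), or tends to infinity in case (c). Products of good series are good.

**Theorem 4.1.** *The series $L(N,T)$ is a quotient of two good series.*

We begin with the torus. The argument refines the logarithmic weights of [12], [13] so that nothing is lost at the radius $p^c$.

**Lemma 4.2.** *Theorem 4.1 holds if $X=\mathbf G_m^n$ and $N=(N_{ii'})_{i,i'\in I}$ is a small matrix of series in the Teichmüller coordinates.*

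*Proof.* Form a directed graph with vertex set $\mathbf Z_{\ge0}^n\times I$. Whenever $w=qu'-u\in\mathbf Z_{\ge0}^n$, there is an edge from $(u,i)$ to $(u',i')$. Its *label* is $(i,i',w)$, and its *weight* is the coefficient of $z^w$ in $N_{ii'}$. Its order and its excess are those of that term.

If the labels are restricted to a finite set, there are only finitely many simple cycles. Indeed, at a vertex of a cycle where $|u'|$ is maximal, we have $q|u'|\le|u'|+|w|$. Hence the Fredholm determinant of the weight matrix,
$$D(T)=\sum_{\mathcal C}(-1)^{\#\text{cycles}}\Bigl(\prod\text{weights}\Bigr)T^{\#\text{edges}},\tag{4.1}$$
is well defined. Here $\mathcal C$ runs over the finite collections of disjoint simple cycles. Dwork's trace formula states that
$$L(N,T)=\prod_{j=0}^nD(q^jT)^{(-1)^{n-j+1}\binom nj}.\tag{4.2}$$

We recall why it holds in this generality. By truncation and specialization, we may assume that $N$ is a finite polynomial matrix with indeterminate coefficients in characteristic zero. Summing $\operatorname{Tr}N(x)\cdots N(x^{q^{m-1}})$ over $\mathbf G_m^n(\mathbf F_{q^m})$ selects, with a factor $(q^m-1)^n$, the exponents for which $\sum_{a<m}q^aw_a=(q^m-1)u_0$ with $u_0$ integral. Through $qu_{a+1}=u_a+w_a$ these correspond to the closed paths of length $m$. This gives (4.2).

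It remains to prove that $D$ is good. Choose $C\ge0$ with $v(N)\ge-C$, and put
$$\eta=C+c,\qquad M=2C+4c,\qquad \rho_0=q^{2+C/c}.$$
Only finitely many labels have order less than $M$. Let $I_0$ be the finite set of indices occurring in them, and let $d_0\ge0$ bound their degrees $|w|$. Put $\rho(u)=\max(1,|u|-d_0)$.

Call a vertex $(u,i)$ *marked* if $\rho(u)<\rho_0$ and $i\notin I_0$. Give $(u,i)$ the potential $c\log_q\rho(u)$, increased by $\eta$ if it is marked. Define the *gain* of an edge by
$$g=\text{order}+\text{potential of source}-\text{potential of target}-c.$$
Potentials cancel along cycles. So a term of (4.1) with $m$ edges has order at least $cm+\sum g$.

On every edge $\rho(u')\le\rho(u)+|w|$. Hence an edge of excess $\varepsilon$ satisfies
$$\text{order}+c\log_q\frac{\rho(u)}{\rho(u')}\ \ge\ \text{order}-c\log_q\Bigl(1+\frac{|w|}{\rho(u)}\Bigr)\ \ge\ \varepsilon.\tag{4.3}$$
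In particular $g\ge\varepsilon-\eta-c\ge-2\eta$. We claim that $g\ge0$ unless the source lies in the finite set $S=\{(u,i):\rho(u)<\rho_0,\ i\in I_0\}$.

If the target is marked, the order is at least $M$ and the potential of the target is at most $2C+3c$. Thus $g\ge0$. If the target is not marked, there are three cases.

1. The source is marked. Then (4.3) gives $g\ge-C+\eta-c=0$.
2. We have $\rho(u)\ge\rho_0$, and the order is at least $M$. If $|w|\le\rho(u)$, then (4.3) gives $g\ge M-2c\ge0$. Otherwise $1+|w|/\rho(u)\le q|w|/\rho_0$, and $g\ge-C+c\log_q\rho_0-2c=0$.
3. We have $\rho(u)\ge\rho_0$, and the order is less than $M$. Then $|w|\le d_0$, so $|u|-d_0\ge q|u'|-2d_0\ge q(|u'|-d_0)$. Since also $\rho(u)\ge q$, we get $\rho(u)\ge q\rho(u')$, and $g\ge0$.

This proves the claim. The edges of a term have distinct sources. So a term with $m\ge1$ edges has order at least
$$cm+\varepsilon_{\max}-\eta-c-2\eta|S|,\tag{4.4}$$
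where $\varepsilon_{\max}\ge-C$ is the largest excess of its edges. This settles case (b).

In case (c), a bound on $\varepsilon_{\max}$ confines the labels to a finite set, and therefore bounds $m$. So $\varepsilon_{\max}\to\infty$ with $m$, uniformly in the term. $\square$

**Lemma 4.3.** *Let $(z,y)$ be obtained from a tower $z$ by a forward or backward step, and let $N(z,y)$ be a small matrix over $\Lambda$. There are small matrices $N^+(z),N^-(z)$ over $\Lambda$ such that, for every $x$,*
$$\det(I-TN_x)=\det(I-TN_x^+)/\det(I-TN_x^-).$$

*Proof.* Suppose first that $y^\sigma=G(z,y)$. Let $\theta$ run over the monomial forms $y^\beta dy_{j_1}\cdots dy_{j_r}$, and put $G^*\theta=G^\beta dG_{j_1}\cdots dG_{j_r}$, where $d$ acts only on $y$. Define a matrix $\mathbf N(z)$ by
$$\mathbf N_{(i,\theta),(i',\theta')}=\text{the coefficient of }\theta\text{ in }N_{ii'}\,G^*\theta'.$$

The family $(G,dG)$ is small in the variables $z,y,dy$, and it is divisible by $\pi$. By Lemma 2.2, the family $(N_{ii'}G^*\theta')$ is small. Moving $\theta$ from the monomial into the index can only increase excesses, so $\mathbf N$ is small. It preserves the form degree $r$. Let $N^+$ and $N^-$ be its parts with $r$ even and $r$ odd.

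Let $z_0,\dots,z_{d-1}$ be any $O$-valued specializations of $z$. Write $G_a=G(z_a,\cdot)$ and $N_a=N(z_a,\cdot)$. On the Banach space of vector valued forms whose coefficients tend to zero, $\mathbf N(z_a)$ is the completely continuous operator $h\mapsto N_aG_a^*h$. Therefore $\mathbf N(z_0)\cdots\mathbf N(z_{d-1})$ is the operator $h\mapsto W\,\Gamma^*h$, where
$$\Gamma=G_{d-1}\circ\cdots\circ G_0,\qquad W(y)=N_0(y)N_1(G_0y)\cdots N_{d-1}(G_{d-2}\cdots G_0y).$$

Let $y_0$ be the fixed point of $\Gamma$. Translation by $y_0$ is an isometric automorphism of our Banach space. After this translation the operator is block triangular for the degree in $y$. Its diagonal blocks are
$$W(y_0)\otimes\operatorname{Sym}^jA\otimes\wedge^rA,$$
where $A$ is the action of the derivative $\Gamma'(y_0)$ on linear forms. The entries of $A$ tend to zero and are divisible by $\pi$, so the product of the determinants of these blocks converges.

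For each $m\ge1$,
$$\prod_{j+r=m}\det\bigl(I-T\,W(y_0)\otimes\operatorname{Sym}^jA\otimes\wedge^rA\bigr)^{(-1)^r}=1.$$
For finite matrices this follows from the identity $\sum_r(-1)^rh_{m-r}e_r=0$ between complete and elementary symmetric polynomials. The general case follows by truncation. Hence the alternating product of the determinants on $r$-forms is $\det(I-TW(y_0))$. For $z_a=z(x^{q^a})$ we have $y_0=y(x)$ and $W(y_0)=N_x$, as required.

Now suppose that $y=G(z,y^\sigma)$. Along the orbit of $x$ we have $y_a=G(z_a,y_{a+1})$. Let $\tilde N(z,y)$ be the transpose of $N(z,G(z,y))$, which is small by Lemma 2.2. The transpose of $N_x$ is
$$\tilde N(z_{d-1},y_d)\tilde N(z_{d-2},y_{d-1})\cdots\tilde N(z_0,y_1).$$
This is the matrix $W$ at the fixed point, for $\tilde N$ and the reversed sequence $z_{d-1},\dots,z_0$. Apply the preceding construction to $\tilde N$ and transpose the two resulting matrices. This restores the order of the product. $\square$

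*Proof of Theorem* 4.1. Replacing $N$ by $N^{\sigma^m}$ does not change its $L$-function. So we may assume that the Teichmüller steps of its tower use regular functions on $X$. After adding more, we may assume that they are the coordinates of a closed embedding $X\subset\mathbf A^n$, with equations $g_1,\dots,g_r$. The same forward and backward equations define a tower on $\mathbf A^n$, so $N$ extends to $\mathbf A^n$.

The product of $[g]^{q(q-1)}$ over the orbit of $x$ is $1$ if $g(x)\ne0$, and $0$ otherwise. By inclusion and exclusion,
$$L(N|_X,T)=\prod_{\Sigma\subset\{1,\dots,r\}}L\Bigl(N\prod_{j\in\Sigma}[g_j]^{q(q-1)},\,T\Bigr)^{(-1)^{|\Sigma|}},$$
where the factors on the right are taken over $\mathbf A^n$.

By Lemma 3.3(ii), each of these matrices is defined by a tower whose Teichmüller part consists of the coordinates. Lemma 4.3 removes the other steps, starting from the last. Finally, we partition $\mathbf A^n$ into coordinate tori and apply Lemma 4.2. $\square$

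## 5. Hodge-Newton decomposition without ordinariness

Replacing $\pi$ by $\pi^{1/e}$ multiplies all orders and slopes by $e$. If $c$ is also multiplied by $e$, admissible matrices remain admissible and the notion of a good series is unchanged. We make such replacements freely.

The next theorem plays the role of Dwork's decomposition [3] and Katz's isogeny theorem [8] for the ring $\mathcal R$.

**Theorem 5.1.** *Let $N$ be an admissible matrix on $X$ and let $s\in\mathbf Q$. After adjoining a root of $\pi$, there is a finite partition of $X$ into affine subvarieties $U$, each carrying a matrix $\Phi\in\mathrm{GL}_h(\mathcal R(U))$ with $h=h(U)\ge0$, such that the following holds. For $x\in U$ of degree $d$, the reciprocal roots of $\det(I-TN_x)$ of order $sd$ are the eigenvalues of $\pi^{sd}\Phi_x$, with multiplicities.*

**Lemma 5.2.** *Let $\mathcal E$ be a complete discretely valued field with uniformizer $\pi$, and let $\sigma$ be an isometric automorphism fixing $\pi$. Let $V$ be a Banach space over $\mathcal E$ with a countable orthonormal basis. Let $\phi$ be a $\sigma$-linear operator whose matrix entries tend to zero, and let $\theta\in\mathbf Z$. Then there is a rational $\lambda\le\theta$ such that $\operatorname{ord}\phi^m-\lambda m$ is bounded below, and is also bounded above if $\lambda<\theta$.*

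*Proof.* Put $\psi=\pi^{-\theta}\phi$ and $V_1=\{v:\psi^mv\to0\}$. We first show that $V_1$ is closed and of finite codimension.

Let $\mathcal T$ be the ring of series $\sum a_m\tau^m$ with $a_m\to0$ and $\tau a=\sigma^{-1}(a)\tau$. Weierstrass division holds in $\mathcal T$, by division in the skew polynomial ring over the residue field and successive approximation. So $\mathcal T$ is a left principal ideal domain whose nonzero left ideals have finite codimension over $\mathcal E$. The cokernel of an injective endomorphism of $\mathcal T^r$ is a finitely generated torsion module. It is therefore finite dimensional over $\mathcal E$.

Let $\mathcal V$ be the Banach space of sequences $(v_0,v_1,\dots)$ tending to zero in $V$. It is a $\mathcal T$-module under
$$a\cdot(v_m)=(\sigma^m(a)v_m),\qquad\tau(v_0,v_1,\dots)=(0,v_0,v_1,\dots).$$
A bounded $\sigma$-linear map $\chi$ of $V$ induces the $\mathcal T$-linear map $\tilde\chi(v_0,v_1,\dots)=(0,\chi v_0,\chi v_1,\dots)$. The map $\Delta=1-\tilde\psi$ is injective. A vector $v$ lies in $V_1$ exactly when $(v,0,0,\dots)\in\Delta\mathcal V$.

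Write $\psi=\psi_1+\psi_2$, where $\|\psi_2\|<1$ and $\psi_1$ takes values in the span $F$ of finitely many basis vectors. Then
$$\Delta=(1-\Theta)(1-\tilde\psi_2),\qquad\Theta=\tilde\psi_1(1-\tilde\psi_2)^{-1}.$$
The image of $\Theta$ lies in the module $\mathcal V_F$ of $F$-valued sequences, which is free of finite rank over $\mathcal T$. Thus $\mathcal V/\Delta\mathcal V$ is a quotient of $\mathcal V_F/(1-\Theta)\mathcal V_F$, and is finite dimensional. By the open mapping theorem, $\Delta\mathcal V$ is closed. This proves the assertion about $V_1$.

By the Banach-Steinhaus theorem, the conclusion of the lemma holds on $V_1$ with $\lambda=\theta$. The conclusion also passes to an extension by a finite dimensional quotient, with the smaller of the two values of $\lambda$. Indeed, if a triangular operator has diagonal blocks $\phi_1,\phi_2$ and remaining block $\beta$, then the remaining block of its $m$-th power is $\sum_j\phi_1^j\beta\phi_2^{m-1-j}$.

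It therefore suffices to treat a cyclic space, with basis $e,\phi e,\dots,\phi^{r-1}e$ and relation $\phi^re=\sum_{j=1}^ra_j\phi^{r-j}e$. Let $\lambda$ be the minimum of $\theta$ and the numbers $(\operatorname{ord}a_j)/j$. After adjoining $\pi^\lambda$, the operator $\pi^{-\lambda}\phi$ preserves the lattice spanned by the $(\pi^{-\lambda}\phi)^je$ with $j<r$. If $\lambda<\theta$, the $r$-th power of its reduction does not kill $e$. The reduction is then not nilpotent, so all powers of $\pi^{-\lambda}\phi$ have norm one. $\square$

**Lemma 5.3.** *Let $X$ be irreducible, $N$ admissible, and $\theta$ a positive integer. After adjoining a root of $\pi$ and restricting to a dense affine open set $U$, one of the following holds.*

(i) *At every point all reciprocal roots of $\det(I-TN_x)$ have slope at least $\theta$.*

(ii) *There are $\lambda<\theta$, a matrix $\Phi\in\mathrm{GL}_h(\mathcal R(U))$ with $h\ge1$, and an admissible matrix $N'$, such that for all $x\in U$,*
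$$\det(I-TN_x)=\det(I-T\pi^{\lambda d}\Phi_x)\det(I-TN'_x).$$

*Proof.* Let $\mathcal R_\eta$ be the direct limit of the $\mathcal R(U)$ over the dense affine open sets. By Proposition 3.4 it is local with maximal ideal $(\pi)$, and its residue field is the perfect closure of the function field. It has no $\pi$-torsion, so its completion is a discrete valuation ring. Let $\mathcal E$ be the fraction field of this completion.

Apply Lemma 5.2 to the operator $\phi$ with matrix $N$ over $\mathcal E$. Since $N$ is integral, $\lambda\ge0$. Adjoin $\pi^\lambda$ and put $\psi=\pi^{-\lambda}\phi$.

Let $L$ be the unit ball of $V$. The lattice $L'=\sum_{m\ge0}\psi^mL$ is bounded and stable under $\psi$. Since $L'=L+\psi L'$, we have $L\subset L'\subset L+F$ for the span $F$ of finitely many basis vectors. So changing finitely many basis vectors makes the matrix of $\psi$ integral.

Modulo $\pi$ this matrix has finitely many nonzero entries. By Fitting's lemma, another finite change of basis makes its reduction the direct sum of an invertible block of size $h$, a strictly upper triangular block of finite size $r$, and zero. Multiply the $j$-th basis vector of the triangular block by $\pi^{j/e}$, where $e>r$, and take $\pi^{1/e}$ as the new uniformizer. We obtain an invertible matrix $P$, equal to the identity outside a finite block, such that
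$$M=\pi^{-\lambda}P^{-1}NP^\sigma=\begin{pmatrix}M_{00}&M_{01}\\M_{10}&M_{11}\end{pmatrix}$$
is integral, $M_{00}$ is invertible modulo $\pi$, and the other three blocks are divisible by $\pi$. If $\lambda<\theta$, then $\psi^m$ does not tend to zero, so $h\ge1$.

These properties survive a small perturbation of the finite block of $P$. So we may take $P$, and hence $P^{-1}$, over $\mathcal R_\eta[1/\pi]$. Then $\pi^bM$ is admissible on some $U$, for large $b$. All but finitely many of its entries are divisible by $\pi^{b+1}$ on $U$. The others acquire the required divisibility after shrinking $U$. By Proposition 3.4 we may thus assume that $M_{00}\in\mathrm{GL}_h(\mathcal R(U))$ and that each other block is $\pi$ times an admissible matrix. If $\lambda=\theta$, we are in case (i).

Otherwise, consider the equation
$$Y=(M_{10}+M_{11}Y^\sigma)\sum_{j\ge0}(-M_{00}^{-1}M_{01}Y^\sigma)^jM_{00}^{-1}$$
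for a matrix $Y$ with $h$ columns. Express $M_{00}^{-1}$ and the other blocks, divided by $\pi$, over a common tower. By Lemma 2.2 the right side is then a small family, divisible by $\pi$, in that tower and the entries of $Y^\sigma$. So the equation is a backward step, and its solution $Y$ is admissible. With $Q=\begin{pmatrix}I&0\\Y&I\end{pmatrix}$ we get
$$Q^{-1}MQ^\sigma=\begin{pmatrix}M_{00}+M_{01}Y^\sigma&M_{01}\\0&M_{11}-YM_{01}\end{pmatrix}.$$
At each $x$, these changes of basis conjugate $N_x$ by a bounded invertible operator. Thus (ii) holds with $\Phi=M_{00}+M_{01}Y^\sigma$ and $N'=\pi^\lambda(M_{11}-YM_{01})$. $\square$

*Proof of Theorem* 5.1. By noetherian induction it suffices to find one nonempty open set $U$, and we may assume that $X$ is irreducible. Fix a positive integer $\theta>s$.

The number of roots of slope less than $\theta$ is bounded independently of $x$. Indeed, the rows of $N$ tend to zero uniformly, so $\operatorname{ord}\wedge^rN\ge\theta r$ for all $r\ge r_0$, say. For such $r$, the coefficient of $T^r$ in $\det(I-TN_x)$ has order at least $\theta rd$. If exactly $r\ge1$ roots have slope less than $\theta$, that coefficient has order less than $\theta rd$. Hence $r<r_0$.

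Apply Lemma 5.3 to $N$, then to $N'$, and so on. Each occurrence of (ii) splits off at least one root of slope less than $\theta$ at every point of a nonempty open set. So (i) occurs after finitely many steps. Take for $\Phi$ the direct sum of the blocks with $\lambda=s$. $\square$

## 6. The unit root theorem in all slopes

Let $N$ be admissible on $X$, and let $N'$ be admissible over $\Lambda$. Put
$$L_s(N^k\otimes N',T)=\prod_x\ \prod_{\operatorname{ord}\alpha=sd}\det\bigl(I-(\pi^{-sd}\alpha)^kT^dN'_x\bigr)^{-1},\tag{6.1}$$
where $\alpha$ runs over the reciprocal roots of $\det(I-TN_x)$. We assume that $R$ has been enlarged as in Theorem 5.1, and that $\Lambda$ is an algebra over the enlarged ring.

**Theorem 6.1.** *For every $k\in\mathbf Z$, the series* (6.1) *is a quotient of two good series.*

*Proof.* It suffices to treat one part $U$ of the partition in Theorem 5.1. The power sum $a_1^k+\dots+a_h^k$ is an integral combination of monomials in $e_1,\dots,e_h,e_h^{-1}$, where the $e_j$ are the elementary symmetric polynomials. Hence (6.1) is a finite product of integer powers of series $L(\Psi\otimes N',T)$. Each $\Psi$ is a tensor product of exterior powers of $\Phi$ and copies of $(\det\Phi)^{-1}$. These matrices are admissible, so Theorem 4.1 applies. $\square$

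*Proof of Theorem* 1.1. In cases (b) and (c) we may assume, by Lemma 2.3, that $B$ is small. Then $N=B(\xi)$ is admissible by Lemma 3.3(i). Partition $X$ into affine subvarieties and apply Theorem 6.1 with $N'=1$.

If $c$ is rational, the numbers $\operatorname{ord}a_m-cm$ attached to a good series lie in a discrete set, so they attain their infimum. The Newton polygon then has only finitely many slopes less than $c$. This gives the last assertion of (b). Case (a) follows from case (c) for all $c'<c$. $\square$

We now let the weight vary. Let $\delta_x$ be the product of the numbers $\pi^{-sd}\alpha$ occurring at $x$. It lies in $R^*$, since it is the product of the values of $\delta=\det\Phi$ over a Frobenius orbit. For $a\in R^*$ write $a=[\bar a]\langle a\rangle$.

**Theorem 6.2.** *Let $\kappa:R^*\to\Lambda^*$ be a continuous character of one of the following kinds.*

(i) *$\Lambda$ is the ring of continuous $R$-valued functions of $(r,\nu)\in\mathbf Z/(q-1)\times\mathbf Z_p$, and $\kappa(a)=[\bar a]^r\langle a\rangle^\nu$.*

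(ii) *$K$ has characteristic zero, and $\kappa(a)=\exp(\nu\log a)$ for $a$ near $1$, with $\nu\in\Lambda[1/p]$.*

*Then Theorem 6.1 remains true when $T^d$ is replaced by $\kappa(\delta_x)T^d$ in* (6.1).

*Proof.* On each $U$ it suffices to write $\kappa(\delta_x)$ as the product, over the orbit of $x$, of a function admissible over $\Lambda$. Such a function can be absorbed into $N'$. We factor $\delta$ and treat the factors separately.

On roots of unity of order dividing $q-1$ we have $\kappa(\zeta)=\sum_{r=0}^{q-2}e_r\zeta^r$, with orthogonal idempotents $e_r\in\Lambda$. So for a factor $[f_0]$ we take the function $\sum e_r[f_0]^r$.

In case (i), Proposition 3.4 gives $\delta=[f_0](1+\pi\beta)$ with $\beta\in\mathcal R(U)$. For the second factor we take $\sum_j\binom\nu j\pi^j\beta^j$.

In case (ii), let $E$ be the Artin-Hasse exponential. Repeated use of Proposition 3.4 gives, for any $m$,
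$$\delta=[f_0]\,(1+\pi^m\beta)\prod_{i=1}^{m-1}E(\pi^i[f_i]),\qquad f_i\in\mathcal P(U),\quad\beta\in\mathcal R(U).$$
For large $m$, the coefficient of $\beta^j$ in $\exp(\nu\log(1+\pi^m\beta))$ lies in $\pi^j\Lambda$. This series handles the second factor.

For a factor $E(\pi^i[f])$ we use splitting functions, as in [9]. For $w\in W(\bar{\mathbf F}_q)$ put
$$E(w,t)=\exp\sum_{j\ge0}\mathrm F^j(w)t^{p^j}/p^j,$$
where $\mathrm F$ is the Witt vector Frobenius. This series is integral, it turns sums in $w$ into products, and $E([a],t)=E([a]t)$. So the orbit product of $E(\pi^i[f])$ is $E(w,\pi^i)$, where $w$ is the trace of $[f(x)]$ to $W(\mathbf F_q)$.

Choose a $\mathbf Z_p$-basis $w_j$ of $W(\mathbf F_q)$ whose dual basis under the trace consists of Teichmüller lifts $[a_j]$. Then $w=\sum n_jw_j$, where $n_j$ is the trace of $[a_jf(x)]$ from $W(\mathbf F_{q^d})$ to $\mathbf Z_p$. By continuity, $\kappa(E(w_j,\pi^i))=E(\gamma_j)$ for some $\gamma_j\in\Lambda$ of positive order. Thus
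$$\kappa(E(w,\pi^i))=\prod_jE(\gamma_j)^{n_j}.$$
This is the orbit product of the admissible function $\prod_j\prod_{0\le b<\log_pq}E(\gamma_j[a_jf]^{p^b})$. $\square$

Suppose the slope has multiplicity one, and take $k=0$. In case (c), part (i) gives the strong families of [13, Theorems 6.1 and 7.1] on the closed disc itself. Part (ii) applies to the power bounded functions on any affinoid in the space of locally $K$-analytic characters of $R^*$. It therefore gives the two variable continuation of [6] under logarithmic decay, with the same radius $p^c$ at every weight.

## 7. Optimality

On $\mathbf G_m$, with $\sigma(z)=z^q$, consider the rank one unit root module
$$g_b=1+\sum_{\ell\ge1}b_\ell z^{q^\ell-1},\qquad b_\ell\in\pi R,\quad b_\ell\to0.$$
In the graph of Lemma 4.2, the only cycle through $u=0$ is a loop of weight $1$. Let $D_b(T)=1+\sum a_mT^m$ be the sum (4.1) taken over the vertices $u\ge1$. The estimate (4.4) applies to its terms. By (4.2),
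$$L(g_b,T)=\frac{1-T}{1-qT}\cdot\frac{D_b(T)}{D_b(qT)}.\tag{7.1}$$
If $g_b$ satisfies (a), then $D_b$ converges on $|T|<p^c$, and $D_b(qT)$ converges on the closed disc. In that case $L(g_b,T)$ is of bounded type, or meromorphic on the closed disc, exactly when $D_b$ is.

An edge of weight $1$ has $qu'/u=1$. An edge of weight $b_\ell$ has $qu'/u\le q^\ell$, with equality only for $u=1$. Multiplying along cycles, we see that every term of $a_m$ has the form
$$\pm b_{\ell_1}\cdots b_{\ell_r},\qquad r\ge1,\quad\ell_1+\dots+\ell_r\ge m.$$
Exactly one term has $r=1$ and $\ell_1=m$. It comes from the cycle $1\to q^{m-1}\to\dots\to q\to1$ and equals $-b_m$.

Write $a=-b+Q(b)$, and put $\mu(b)=\inf_\ell(\operatorname{ord}b_\ell-c\ell)$ and $\gamma=\min(c,1)$. The description of the terms gives $Q(0)=0$ and
$$\mu\bigl(Q(b)-Q(b')\bigr)\ge\mu(b-b')+\gamma\qquad\text{if }\mu(b),\mu(b')\ge1.\tag{7.2}$$

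*Proof of Theorem* 1.2. Sufficiency is Theorem 1.1. We prove necessity.

(c) Suppose that $\omega(\ell)\le c\ell+M$ on an infinite set $\Sigma$, where $M\ge1$. Put $b_\ell=\pi^{\lceil c\ell+M\rceil}$ on $\Sigma$ and $b_\ell=0$ elsewhere. Then $g_b$ has profile $\omega$ and satisfies (a).

Shrink $\Sigma$ so that its gaps tend to infinity and so that, on $\Sigma$, the numbers $\operatorname{ord}b_\ell-c\ell$ lie in an interval $[M',M'+\gamma/2)$ with $M'\ge1$. By (7.2), $\operatorname{ord}a_m-cm$ is less than $M'+\gamma/2$ for $m\in\Sigma$. It is at least $M'+\gamma$ for all other $m\ge1$.

If $D_b$ were meromorphic on the closed disc, then $PD_b$ would converge there for some nonzero polynomial $P=\sum P_jT^j$. Choose $j$ minimizing $\operatorname{ord}P_j-cj$. For large $\ell\in\Sigma$, the term $P_ja_\ell$ strictly dominates the others in the coefficient of $T^{\ell+j}$ of $PD_b$. So the order of this coefficient exceeds $c(\ell+j)$ by only a bounded amount, a contradiction.

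(a) If $\liminf\omega(\ell)/\ell<c'<c$, apply (c) with $c'$.

(b) Suppose that $\omega(\ell_i)-c\ell_i\to-\infty$, and put
$$e_i=\bigl\lceil\max\bigl(\omega(\ell_i),\,c\ell_i-\sqrt{\ell_i}\bigr)\bigr\rceil.$$
Let $b_{\ell_i}=\pi^{e_i}$, and let the other $b_\ell$ vanish. We choose a subsequence inductively, subject to two conditions. First, $1\le e_1<e_2<\cdots$ and $e_i\le c\ell_i$. Second, the coefficient of $T^{\ell_i}$ in the determinant formed from $b_{\ell_1},\dots,b_{\ell_{i-1}}$ alone has order greater than $c\ell_i$. The second condition holds for large $\ell_i$ by (4.4), since a polynomial satisfies (c).

Then $g_b$ has profile $\omega$ and satisfies (a). Apart from $-b_{\ell_i}$, every term of $a_{\ell_i}$ involving some $b_{\ell_j}$ with $j\ge i$ has order greater than $e_i$. The sum of the terms involving only $j<i$ also has order greater than $e_i$. Hence
$$\operatorname{ord}a_{\ell_i}-c\ell_i=e_i-c\ell_i\longrightarrow-\infty,$$
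and $D_b$ is unbounded on the open disc. Gauss norms are multiplicative and nondecreasing in the radius, so an analytic function of bounded type is bounded. Thus $D_b$ is not of bounded type. $\square$

The same computation shows that, up to rational factors, the conclusion of Theorem 1.1(c) cannot be strengthened.

**Theorem 7.1.** *Let $f$ be a quotient of two series in $1+TK[[T]]$ that converge on $|T|\le p^c$. Then $f$ is a rational function times $L(g_b,T)$, for some $g_b$ satisfying* (c).

*Proof.* Let $\mathcal B$ be the complete space of sequences $b$ with $\mu(b)\ge1$ and $\operatorname{ord}b_\ell-c\ell\to\infty$. Apply Weierstrass preparation to the numerator and the denominator, and divide each unit factor by a long truncation of itself. This writes $f$ as a rational function times a series $U=1+\sum u_mT^m$ with $(u_m)\in\mathcal B$.

The series $D=\prod_{j\ge0}U(q^jT)=1+\sum a_mT^m$ also has $a\in\mathcal B$, and $D(T)/D(qT)=U$. By (4.4) and (7.2), the map $b\mapsto Q(b)-a$ is a contraction of $\mathcal B$. Its fixed point satisfies $D_b=D$, and (7.1) completes the proof. $\square$
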